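\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{gtheorem}{Theorem}
\newtheorem{gcorollary}[gtheorem]{Corollary}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Cut}{\mathrm{mincut}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Capacity}{\mathrm{cap}}

\begin{document}

\title{The Minimum Cut of a Randomly Weighted Graph:\\
Strongly Connected Reliability is Inapproximable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that each arc of a digraph survives independently with probability $p$.
The probability that a given root still reaches every vertex admits a
\emph{fully polynomial time randomized approximation scheme (FPRAS)}.
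In Eulerian digraphs, so does the probability that strong connectivity is lost.

We show that the probability that strong connectivity is \emph{retained}, known
as the \emph{strongly connected reliability}, is NP-hard to approximate for
every fixed rational $0 < p < 1$.
It is hard within an exponential factor on Eulerian digraphs of in-degree at
most two, and within a nearly exponential factor on planar digraphs of total
degree at most three.
In particular, unless $\mathrm{NP} = \mathrm{RP}$, there is no FPRAS for
counting strongly connected spanning subgraphs, or for any moment of the
minimum cut of a digraph with identically distributed weights.
For undirected graphs, we show that the probability of remaining
$k$-edge-connected is NP-hard to approximate within an exponential factor
whenever $k \geq 12$ and $k (1 - p) / p$ exceeds an absolute constant.
\end{abstract}

\section{Introduction}
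\label{section:Introduction}
When the links of a network are governed by chance, its basic parameters are
random variables, and computing their statistical features exactly is usually
\#P-hard \cite{BCP95}.
Emek, Korman, and Shavitt \cite{EKS09} asked which of these features can be
approximated.
They gave an FPRAS for the moments of the diameter, the radius, and the minimum
spanning tree weight of an undirected graph, and they proposed directed graphs
and network flow properties as further subjects of study.

Behind each such question stands a \emph{reliability} problem, obtained by
allowing only the weights $0$ and $1$.
The problems in which all vertices must stay connected have so far yielded to
approximation algorithms, one after another.
Karger \cite{Karg99} approximates the probability that an undirected graph
becomes disconnected, and Guo \& Jerrum \cite{GJ19} approximate the probability
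that it stays connected.
Most recently, Chen \& Liu \cite{CL26} approximate the probability that a root
reaches all vertices of an arbitrary digraph.
This paper treats the two natural requirements that come next: every vertex of
a digraph should reach every other vertex, and an undirected graph should stay
$k$-edge-connected.
We show that the line of algorithms cannot be extended to either one.

\paragraph{The model.}
Fix a rational $0 < p < 1$ and let $q = 1 - p$.
Every arc of a digraph (or edge of a graph) independently takes on weight $1$
with probability $p$ and weight $0$ with probability $q$.
We say that it \emph{survives} in the former case and that it \emph{fails} in
the latter.
Throughout, $n$ is the number of vertices of the input.
A digraph is \emph{Eulerian} if the in-degree of each vertex equals its
out-degree.

\paragraph{Cut properties.}
For a digraph $D$, let $\Cut(D)$ be the minimum total weight of the arcs
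leaving a non-empty proper subset of the vertices.
For an undirected graph $G$, define $\Cut(G)$ by the edges crossing such a
subset.
We study
$$
\Rel(D) = \Prob(\Cut(D) \geq 1)
\qquad \text{and} \qquad
\Rel_k(G) = \Prob(\Cut(G) \geq k) ~ .
$$
The first quantity is the \emph{strongly connected reliability} of $D$, that
is, the probability that the surviving arcs form a strongly connected spanning
subgraph.
The second is the probability that the surviving edges form a
$k$-edge-connected spanning subgraph.
For $p = 1 / 2$, these quantities count such subgraphs, up to normalization.

To approximate $R$ \emph{within a factor} $A$ is to return a number in
$[R / A, A R]$.
If this task is NP-hard, then a randomized polynomial time algorithm performing
it with probability $3 / 4$ would imply $\mathrm{NP} = \mathrm{RP}$.

\paragraph{Our contribution.}
Our main result is established in Sections \ref{section:Reduction} and
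\ref{section:EulerianPlanar}.

\begin{gtheorem} \label{gtheorem:Directed}
Fix any rational $0 < p < 1$. \\
(a) There exists some $c > 1$ such that it is NP-hard to approximate $\Rel(D)$
within a factor $c^n$, even for simple Eulerian digraphs whose in-degrees and
out-degrees are at most $2$. \\
(b) For every $0 < \delta < 1$, it is NP-hard to approximate $\Rel(D)$ within a
factor $2^{n^{1 - \delta}}$, even for simple planar digraphs whose total degrees
are at most $3$.
\end{gtheorem}

Part (a) is best possible up to the value of $c$.
Indeed, a strongly connected digraph has a strongly connected spanning subgraph
with at most $2 n - 2$ arcs, so $p^{2 n} \leq \Rel(D) \leq 1$.
The restriction to Eulerian digraphs matters because on this very class
$1 - \Rel(D)$ admits an FPRAS \cite{Karg99}.
Notice also that $D$ is strongly connected if and only if a root reaches all
vertices and all vertices reach the root.
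By \cite{CL26}, the probability of each of these two events admits an FPRAS,
whereas the probability of their intersection does not.

In an undirected graph, $\Exp[\Cut(G)]$ admits an FPRAS.
It equals $\Rel_1(G)$ times the conditional expectation of $\Cut(G)$ given
connectivity, and since $\Cut(G)$ then lies between $1$ and the number of
edges, the sampler of \cite{GJ19} estimates the second factor.
The directed analogue of this statement is false unless
$\mathrm{NP} = \mathrm{RP}$.

\begin{gcorollary} \label{gcorollary:Moments}
For every fixed rational $0 < p < 1$, there exists some $c > 1$ such that the
expectation, each higher moment, and the variance of $\Cut(D)$ are NP-hard to
approximate within a factor $c^n$, even for Eulerian digraphs.
\end{gcorollary}

For undirected graphs, hardness appears in the upper tail.
The following theorem is established in Section~\ref{section:Undirected}.

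\begin{gtheorem} \label{gtheorem:Undirected}
There exists an absolute constant $C$ with the following property.
For every integer $k \geq 12$ and rational $0 < p < 1$ with $k q / p \geq C$,
there exists some $c > 1$ such that it is NP-hard to approximate $\Rel_k(G)$
within a factor $c^n$, even for simple graphs.
\end{gtheorem}

Thus, for every fixed $p$ and every sufficiently large fixed $k$, there is no
FPRAS for $\Rel_k(G)$ unless $\mathrm{NP} = \mathrm{RP}$.
In contrast, there is one for $1 - \Rel_k(G)$ \cite{Karg99}.

\paragraph{Related work.}
Ball et al.\ \cite{BCP95} survey the classical work on reliability.
Strongly connected reliability has been studied as a polynomial in $p$, for
example by Brown \& Li \cite{BL05}.
We are not aware of an earlier approximation scheme or inapproximability result
for it at $p = 1 / 2$, or at any fixed $p$ close to $1$.
The same applies to $\Rel_k$ for $k \geq 2$.

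If $p$ may be very small, then hardness is immediate, because $\Rel(D)$ is
dominated by the Hamiltonian cycles of $D$ whenever these exist.
In other reliability problems, a small survival probability is simulated by a
long path.
This device is not available here.
Each inner vertex of the path must keep an incoming and an outgoing arc, so the
arcs of the path are forced to survive.

Closely related problems are tractable.
Feng, Fu, and Guo \cite{FFG26} give an FPRAS for two-terminal reliability in
directed and undirected graphs, and Chen \& Liu \cite{CL26} give one for
counting the strongly connected orientations of an undirected graph.
On the negative side, two-terminal \emph{un}reliability is \#BIS-hard
\cite{FG24,FFG26}, but it is not known to be NP-hard to approximate.

Our reductions use three earlier ideas.
Two long parallel paths form a system with two well separated phases; this
example appears in \cite{FFG26} as a bottleneck for a Markov chain.
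Joining two-phase gadgets by many weakly repelling connections is the strategy
behind the hardness results for the hard-core model \cite{DFJ02,Sly10}.
The packing instance in Section~\ref{section:Undirected} is a variant of the
one used by Garg, Vazirani, and Yannakakis \cite{GVY97} for integral
multicommodity flow in trees.

\paragraph{Techniques.}
The reduction exploits the fact that one arc plays two roles: it helps its head
to be reached, and it helps its tail to reach the rest of the network.

Every vertex of a cubic graph $F$ is represented by a \emph{switch}.
A switch can be entered either along a long \emph{track} or along a long
\emph{bypass}.
Both are unlikely to survive, so the switch is in one of two phases: either all
arcs of its track survive, or a bypass survives and the arcs of the track are
free to fail.

The phase is read off through the second role of these arcs.
When a track arc fails, its tail needs another exit.
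We give each such tail one more outgoing arc, which leads into a \emph{link}
joining two switches.
No arc leads from a link into a switch, so the links cannot spoil the phases.
Nevertheless, a link slightly penalizes the event that both of its switches are
free; the sign of this interaction comes from Cassini's identity.
Many parallel links make the penalty large, and $\Rel(D)$ becomes, exactly, a
known multiple of a sum dominated by the largest independent sets of $F$.

\section{Preliminaries}
\label{section:Preliminaries}

\paragraph{Firm arcs.}
It will be convenient to construct \emph{networks}.
A network is a loopless digraph, possibly with parallel arcs, in which some
arcs are \emph{firm} and always survive.
The other arcs are \emph{fragile} and survive independently with probability
$p$.
The definition of $\Rel$ extends to networks in the obvious way.

\begin{proposition} \label{proposition:FirmArcs}
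Let $D$ be a network with $b$ arcs and no isolated vertices that is Eulerian
(respectively, planar).
In polynomial time, one can construct an integer $\varphi$ and a simple digraph
$D^*$ with $O(b)$ vertices and no firm arcs such that
$\Rel(D^*) = p^{2 \varphi} \cdot \Rel(D)$.
The digraph $D^*$ is Eulerian with in-degrees and out-degrees at most $2$
(resp., planar with total degrees at most $3$).
If $D$ has a firm arc, then $D^*$ has a vertex of out-degree $1$.
\end{proposition}
\begin{proof}
First replace each vertex by a directed cycle of firm arcs, where a cycle of
length $1$ is just a vertex.
In the Eulerian case, a vertex of in-degree $j$ becomes a cycle of length $j$,
and each vertex of the cycle receives one old incoming arc and one old outgoing
arc.
In the planar case, the cycle has one vertex for each old incident arc, in the
cyclic order of a plane drawing.
Contracting a firm cycle does not affect strong connectivity, so $\Rel$ is
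unchanged.
No two old arcs now share a tail.

Let $\varphi = O(b)$ be the number of firm arcs at this point, and replace each
of them by a directed path of two fragile arcs.
The middle vertex has in-degree and out-degree $1$, so strong connectivity
requires all $2 \varphi$ new arcs to survive.
When they do, they act as the firm arcs did.
The resulting digraph is simple and has the stated properties.
\end{proof}

\paragraph{Strings without consecutive failures.}
Let $P_j$ be the probability that in a sequence of $j$ fragile arcs, no two
consecutive arcs both fail.
Then $P_0 = P_1 = 1$, and considering the last arc gives
\begin{equation} \label{equation:Recurrence}
P_{j} = p P_{j - 1} + p q P_{j - 2} \qquad \text{for every } j \geq 2 ~ .
\end{equation}
We fix the constants
$$
\kappa = \frac{P_4 P_6}{P_5^2} ~ , \qquad
\rho = \frac{P_5}{p P_4} ~ , \qquad
\Lambda = \min\{ 1 / \kappa, \rho \} ~ .
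$$

\begin{observation} \label{observation:Cassini}
We have $0 < \kappa < 1$ and $\rho > 1$, hence $\Lambda > 1$.
\end{observation}
\begin{proof}
Let $\Delta_j = P_j P_{j + 2} - P_{j + 1}^2$.
By (\ref{equation:Recurrence}), for $j \geq 1$,
$$
\Delta_j
= P_j (p P_{j + 1} + p q P_j) - P_{j + 1} (p P_j + p q P_{j - 1})
= -p q \Delta_{j - 1} ~ .
$$
Since $\Delta_0 = -q^2$, we get $\Delta_4 = -p^4 q^6 < 0$, so $\kappa < 1$.
Moreover, $P_5 = p P_4 + p q P_3 > p P_4$.
\end{proof}

For example, when $p = 1 / 2$, we have $\kappa = 168 / 169$ and
$\rho = 13 / 8$.

\paragraph{Hard problems.}
Let $\alpha(F)$ be the size of a maximum independent set of a graph $F$.
An instance of \emph{3-dimensional matching} is a set of triples in
$X \times Y \times Z$, where $X$, $Y$, and $Z$ are disjoint.
Its value $\nu$ is the maximum number of pairwise disjoint triples.
We rely on the following known results.
Parts (a) and (c) follow from \cite{AK00} and \cite{Kann91}, respectively,
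together with the PCP theorem \cite{ALMSS98}; explicit gaps are given in
\cite{CC06}.
For part (b), see \cite{Moha01}.

\begin{theorem} \label{theorem:Gaps}
There exists a constant $\delta_0 > 0$ such that the following problems are
NP-hard. \\
(a) Given a cubic graph $F$ on $N$ vertices and an integer $a$, distinguish
$\alpha(F) \geq a$ from $\alpha(F) \leq a - \delta_0 N$. \\
(b) Given a connected planar cubic graph $F$ and an integer $a$, decide whether
$\alpha(F) \geq a$. \\
(c) Given an instance of 3-dimensional matching with $m$ triples, in which each
element lies in at least one and at most three triples, and an integer $a$,
distinguish $\nu \geq a$ from $\nu \leq a - \delta_0 m$.
\end{theorem}

\section{A reduction from independent sets}
\label{section:Reduction}
In this section we consider a cubic graph $F$ on $N$ vertices and integers
$t \geq 1$ and $1 \leq M \leq 3 t$.
Put $d = 3 t$ and $s = 1 - q^2$.
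Let $F_t$ be the $d$-regular multigraph obtained from $F$ by replacing each
edge with $t$ parallel edges, and number the edges at each vertex of $F_t$ from
$1$ to $d$.
Our goal is the following theorem, which concerns the network defined
immediately below it.

\begin{theorem} \label{theorem:Reduction}
Suppose that $s \Lambda^t \geq 2$.
In time polynomial in $N$ and $t$, one can compute a length $L = O(t)$ and
positive rationals $K$ and $\lambda$, with $\lambda \geq s \Lambda^t / 2$, such
that the network $D$ has $O(N t M)$ arcs and satisfies
$$
K \cdot \lambda^{\alpha(F)}
~ \leq ~ \Rel(D)
~ \leq ~ K \cdot 2^N \lambda^{\alpha(F)} ~ .
$$
The constants hidden in the asymptotic notation depend only on $p$.
\end{theorem}

\paragraph{The network.}
The network $D$ consists of \emph{hubs}, which are single vertices, of one
switch for each vertex of $F_t$, and of one link for each edge of $F_t$.
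Each switch is assigned a hub called its \emph{root}.
Each link is assigned two hubs, possibly equal, called its \emph{flanks}.
The only requirement on these assignments is: \\
\textbf{(H)}
The graph on the hubs in which the two flanks of every link are adjacent is
connected. \\
We specify the hubs in Section~\ref{section:EulerianPlanar}.

A \emph{switch} with root $r$ has vertices $a_1, \dots, a_d$ and
$v = a_{d + 1}$, and it contains the following.
\begin{itemize}
\item
A firm arc $(r, a_1)$ and firm arcs $(v, a_j)$ for $1 \leq j \leq d$.
\item
The \emph{track}, which consists of the fragile arcs $e_j = (a_j, a_{j + 1})$
for $1 \leq j \leq d$.
\item
$M$ \emph{bypasses}.
A bypass is a sequence of vertices $r = b_0, b_1, \dots, b_L = v$ whose inner
vertices are new.
For each $1 \leq l \leq L$, it has two parallel fragile arcs
$(b_{l - 1}, b_l)$ and one firm arc $(b_l, b_{l - 1})$.
\end{itemize}
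A bypass is \emph{open} if at least one arc survives in each of its $L$ pairs
of fragile arcs.
A given switch has an open bypass with probability
$$
\beta = \beta(L) = 1 - (1 - s^L)^M ~ .
$$

Consider an edge of $F_t$ that has number $j$ at one endpoint and number $j'$
at the other.
Let $u$ be the vertex $a_j$ of the first switch and let $u'$ be the vertex
$a_{j'}$ of the second.
Let $e$ and $e'$ be the track arcs leaving $u$ and $u'$; we call them the
\emph{end arcs} of the corresponding \emph{link}.
The link has three new vertices $z, y, z'$ and four fragile arcs:
$$
u \xrightarrow{~f~} z \xleftarrow{~g~} y \xrightarrow{~g'~} z'
\xleftarrow{~f'~} u' ~ .
$$
For each of its two flanks $h$, it also has the firm arcs $(h, y)$, $(z, h)$,
and $(z', h)$.
If the flanks coincide, then these arcs appear twice.
Note that every track arc is an end arc of exactly one link.

\begin{lemma} \label{lemma:Characterization}
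The surviving arcs of $D$ form a strongly connected spanning subgraph if and
only if both of the following hold. \\
\textbf{(C1)}
In every switch, all track arcs survive or some bypass is open. \\
\textbf{(C2)}
In every link, no two consecutive arcs of the sequence $e, f, g, g', f', e'$
both fail.
\end{lemma}
\begin{proof}
Suppose that the subgraph is strongly connected.
The pair $e, f$ consists of all arcs leaving $u$.
The pair $f, g$ consists of all arcs entering $z$, and the pair $g, g'$
consists of all arcs leaving $y$.
Similarly, $g', f'$ are all arcs entering $z'$, and $f', e'$ are all arcs
leaving $u'$.
This gives (C2).

For (C1), consider a surviving simple path from the root $r$ of a switch to its
vertex $v$.
Every arc that enters the switch from outside has tail $r$, so the path stays
inside the switch after leaving $r$.
Once $v$ is removed, the switch splits into the set $\{a_1, \dots, a_d\}$ and
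the interiors of the bypasses, with no arcs between these parts.
Therefore the path either traverses the entire track or traverses an entire
bypass.

Conversely, assume (C1) and (C2).
In every link, one of $g$ and $g'$ survives, so each flank reaches the other
through $y$ and one of $z, z'$.
By (H), all hubs reach each other.
It remains to show that every other vertex is reached from some hub and reaches
some hub.

In a switch, $r$ reaches $v$ by (C1), and $v$ reaches all other vertices of the
switch along firm arcs.
The vertex $v$ and the inner vertices of the bypasses reach $r$ along firm
arcs.
By (C2), each $a_j$ with $j \leq d$ has a surviving arc either to $a_{j + 1}$
or to a link vertex that has a firm arc to a hub.
By downward induction on $j$, each $a_j$ reaches a hub.

In a link, $y$ is entered by a firm arc from a hub, and $z$ and $z'$ have firm
arcs to a hub.
By (C2), $y$ has a surviving arc to $z$ or $z'$.
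Also by (C2), each of $z$ and $z'$ is entered by a surviving arc from $y$ or
from a switch.
The assertion follows.
\end{proof}

\paragraph{The reliability of the network.}
For $I \subseteq V(F)$, let $\iota(I)$ be the number of edges of $F$ with both
endpoints in $I$.
Define
$$
K = \left( (1 - \beta) p^d \right)^N P_4^{d N / 2}
\qquad \text{and} \qquad
\lambda = \frac{\beta}{1 - \beta} \cdot \rho^d ~ .
$$

\begin{lemma} \label{lemma:Identity}
$\displaystyle
\Rel(D) = K \sum_{I \subseteq V(F)} \lambda^{|I|} \kappa^{t \, \iota(I)}$.
\end{lemma}
\begin{proof}
Let $A_i$ be the event that all track arcs of switch $i$ survive, and let $B$
be the event (C2).
The bypasses of different switches are independent of each other and of these
events.
Conditioned on all arcs outside the bypasses, switch $i$ satisfies (C1) with
probability $\beta + (1 - \beta) \mathbf{1}_{A_i}$.
By Lemma~\ref{lemma:Characterization},
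\begin{align*}
\Rel(D)
& = \Exp \Big[ \mathbf{1}_B \prod_{i \in V(F)}
\left( \beta + (1 - \beta) \mathbf{1}_{A_i} \right) \Big] \\
& = \sum_{I \subseteq V(F)} \beta^{|I|} (1 - \beta)^{N - |I|} \,
p^{d (N - |I|)} \, \Prob \Big( B ~ \Big| ~ \bigcap_{i \notin I} A_i \Big) ~ .
\end{align*}
The sequences in (C2) belonging to different links are disjoint, so the last
probability is a product over the links.
An end arc that is conditioned to survive can be dropped from its sequence.
Hence a link with exactly $j \in \{0, 1, 2\}$ of its two switches in $I$
contributes $P_{4 + j}$.
The numbers of links with $j = 2$, $1$, and $0$ are
$$
t \, \iota(I) ~ , \qquad
d |I| - 2 t \, \iota(I) ~ , \qquad
d N / 2 - d |I| + t \, \iota(I) ~ ,
$$
respectively.
Therefore the product equals
$P_4^{d N / 2} (P_5 / P_4)^{d |I|} \kappa^{t \, \iota(I)}$.
Substituting this above gives the identity.
\end{proof}

\paragraph{Choosing the length of the bypasses.}
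We want $\lambda$ to be large, but not so large as to pay for an edge inside
$I$.

\begin{lemma} \label{lemma:Length}
There exists a length $L = O(t)$, computable in time polynomial in $t$, for
which $s \Lambda^t / 2 \leq \lambda \leq \Lambda^t$.
\end{lemma}
\begin{proof}
Let $\tau = (\Lambda / \rho^3)^t$.
Since $1 < \Lambda \leq \rho$, we have $\tau < 1$.
Let $L$ be the smallest positive integer with
$\beta(L) / (1 - \beta(L)) \leq \tau$.
Then $\lambda \leq \tau \rho^{3 t} = \Lambda^t$.
The defining inequality holds as soon as $M s^L \leq \tau / 2$, because
$\beta(L) \leq M s^L$.
Thus $L = O(t)$, and it can be found by exact rational arithmetic.

For the lower bound, it suffices to show that $\beta(L) \geq s \tau / 2$.
If $L = 1$, then $\beta(L) \geq s$.
Otherwise, the minimality of $L$ gives
$\beta(L - 1) > \tau / (1 + \tau) > \tau / 2$.
The function $x \mapsto 1 - (1 - x)^M$ is concave on $[0, 1]$ and vanishes at
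$0$, so $\beta(L) \geq s \beta(L - 1) > s \tau / 2$.
\end{proof}

We are now ready to prove Theorem~\ref{theorem:Reduction}.
Choose $L$ as in Lemma~\ref{lemma:Length}.
The network has $O(N d + N M L) = O(N t M)$ arcs.
Moreover, $\lambda \geq s \Lambda^t / 2 \geq 1$ and
$\lambda \kappa^t \leq (\Lambda \kappa)^t \leq 1$.
Deleting from $I$ one endpoint of each edge inside it leaves an independent
set, so $|I| - \iota(I) \leq \alpha(F)$.
Consequently, every term of the sum in Lemma~\ref{lemma:Identity} satisfies
$$
\lambda^{|I|} \kappa^{t \, \iota(I)}
\leq \lambda^{|I| - \iota(I)}
\leq \lambda^{\alpha(F)} ~ ,
$$
with equality when $I$ is a maximum independent set.
The sum has $2^N$ terms, and Theorem~\ref{theorem:Reduction} follows.

\section{Eulerian and planar digraphs}
\label{section:EulerianPlanar}
In this section we derive the two parts of Theorem~\ref{gtheorem:Directed} from
two choices of the hubs and of the parameters $t$ and $M$.

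\paragraph{Eulerian digraphs.}
Use a single hub, so that (H) holds trivially, and take $M = d - 1$.

\begin{observation} \label{observation:Eulerian}
With these choices, the network $D$ is Eulerian.
\end{observation}
\begin{proof}
Each of the vertices $a_1, \dots, a_d$ of a switch has in-degree and out-degree
$2$, and so does each vertex of a link.
An inner vertex of a bypass has in-degree and out-degree $3$.
The vertex $v$ of a switch has in-degree $2 M + 1$ and out-degree $M + d$, and
these are equal.
All vertices other than the hub are balanced, hence so is the hub.
\end{proof}

Let $(F, a)$ be an instance of Theorem~\ref{theorem:Gaps}(a).
Fix a constant $t$, depending only on $p$, such that
$s \Lambda^t / 2 \geq 8^{1 / \delta_0}$.
Apply Theorem~\ref{theorem:Reduction} and
Proposition~\ref{proposition:FirmArcs} to obtain a digraph $D^*$.
It has $n \leq C_p N$ vertices, where $C_p$ depends only on $p$.
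The number $T = p^{2 \varphi} K \lambda^a$ can be computed in polynomial time,
and
\begin{align*}
\alpha(F) \geq a
& \quad \Longrightarrow \quad \Rel(D^*) \geq T ~ , \\
\alpha(F) \leq a - \delta_0 N
& \quad \Longrightarrow \quad
\Rel(D^*) \leq 2^N \lambda^{-\delta_0 N} T \leq 4^{-N} T ~ .
\end{align*}
An approximation within a factor $2^{N / 2}$ distinguishes these cases.
Theorem~\ref{gtheorem:Directed}(a) follows with $c = 2^{1 / (2 C_p)}$.

The digraph $D^*$ has a vertex of out-degree $1$.
Therefore $\Cut(D^*) \in \{0, 1\}$, and every moment of $\Cut(D^*)$ equals
$\Rel(D^*)$.
For the same reason, $\Rel(D^*) \leq p$, so the variance lies between
$q \cdot \Rel(D^*)$ and $\Rel(D^*)$.
The gap of $4^N$ absorbs this constant factor, which proves
Corollary~\ref{gcorollary:Moments}.

\paragraph{Planar digraphs.}
Let $(F, a)$ be an instance of Theorem~\ref{theorem:Gaps}(b), and take $M = 1$.
Fix a plane drawing of $F_t$, and number the edges at each vertex in their
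cyclic order.
Place one hub in each face.
The flanks of a link are the hubs of the faces on the two sides of its edge.
The root of a switch is the hub of the face that contains the corner between
its edges number $d$ and number $1$.
The graph in (H) is then the planar dual of $F_t$, which is connected.

\begin{observation} \label{observation:Planar}
With these choices, the network $D$ is planar.
\end{observation}
\begin{proof}
Replace each vertex of $F_t$ by a small disc.
Place $a_1, \dots, a_d, v$ on its boundary in this cyclic order, with $a_j$ at
the end of edge number $j$.
Draw the track and the arc $(v, a_1)$ along the boundary, and draw the other
arcs $(v, a_j)$ inside the disc.
Both $a_1$ and $v$ now lie on the face of the root.
Draw the path $u, z, y, z', u'$ of each link along its edge of $F_t$.

Every connection that remains to be drawn joins a hub to a vertex on the
boundary of its own face.
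These connections can be drawn inside each face as a star.
A bypass replaces one ray of such a star by a path with parallel and
antiparallel arcs, which creates no crossing.
\end{proof}

Given $0 < \delta < 1$, take $t = N^{\lceil 2 / \delta \rceil}$.
We may assume that $N$ exceeds any given constant.
Theorem~\ref{theorem:Reduction} and Proposition~\ref{proposition:FirmArcs}
produce, in polynomial time, a planar digraph $D^*$ with $n = O(N t)$ vertices.
With $T$ defined as before, $\Rel(D^*) \geq T$ if $\alpha(F) \geq a$, and
$\Rel(D^*) \leq 2^N \lambda^{-1} T$ otherwise.
The logarithm of the ratio between these bounds is at least
$$
t \log_2 \Lambda - N - O(1) = \Omega(t) ~ ,
$$
whereas $n^{1 - \delta} = O(N t^{1 - \delta}) = O(t / N)$.
For large $N$, an approximation within a factor $2^{n^{1 - \delta}}$ therefore
decides whether $\alpha(F) \geq a$.
This establishes Theorem~\ref{gtheorem:Directed}(b).

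\section{Undirected graphs}
\label{section:Undirected}
In this section we prove Theorem~\ref{gtheorem:Undirected}, with
$C = 24 \cdot 64^{1 / \delta_0}$.
An undirected edge cannot serve as a one-way exit, so the switches are of no
use here.
Instead, we build a graph whose small cuts are arranged in a tree and encode a
packing problem in the failing edges.
Fix $k$ and $p$ as in the theorem, and consider an instance of
Theorem~\ref{theorem:Gaps}(c) with $m$ triples.

\paragraph{A packing problem on a tree.}
Let $\mathcal{T}$ be the following tree with edge capacities.
The children of its root are the elements of $X \cup Y \cup Z$.
For each triple $\sigma = (x, y, z)$, the vertex $x$ has two children
$a_\sigma$ and $b_\sigma$.
The edges between the root and $X$ have capacity $2$, and all other edges have
capacity $1$.
The triple $\sigma$ gives rise to three \emph{demands}:
$$
\{ a_\sigma, b_\sigma \} ~ , \qquad
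\{ a_\sigma, y \} ~ , \qquad
\{ b_\sigma, z \} ~ .
$$
A demand \emph{uses} the edges of the tree path between its two vertices.
Let $\ell(e)$ be the number of demands that use the tree edge $e$; then
$\ell(e) \leq 6$.
A set of demands is \emph{feasible} if each edge $e$ is used by at most
$\Capacity(e)$ of them.

\begin{lemma}[cf.\ \cite{GVY97}] \label{lemma:Packing}
The maximum size of a feasible set is $m + \nu$.
\end{lemma}
\begin{proof}
The demand $\{ a_\sigma, b_\sigma \}$ excludes the other two demands of
$\sigma$.
Hence a feasible set contains at most two demands of $\sigma = (x, y, z)$.
If it contains two, then they are $\{ a_\sigma, y \}$ and $\{ b_\sigma, z \}$,
and they saturate the edges joining the root to $x$, $y$, and $z$.
The triples with two demands are therefore pairwise disjoint.
Conversely, take these two demands for each triple of a maximum matching, and
take $\{ a_\sigma, b_\sigma \}$ for every other triple.
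The resulting set is feasible.
\end{proof}

\paragraph{The graph.}
Let $M = \lfloor k / 12 \rfloor \geq k / 24$ and
$\mu = M q / p \geq 64^{1 / \delta_0}$.
Define a multigraph $G$ on the vertices of $\mathcal{T}$ as follows.
Each demand is represented by $M$ parallel fragile edges between its two
vertices.
Each tree edge $e$ is represented by $k + \Capacity(e) - M \ell(e)$ parallel
firm edges.
This number is at least $k - 6 M \geq k / 2$.

\begin{lemma} \label{lemma:UndirectedBounds}
$p^{3 m M} \mu^{m + \nu}
\leq \Rel_k(G)
\leq 8^m p^{3 m M} \mu^{m + \nu}$.
\end{lemma}
\begin{proof}
A cut that is crossed by at least two edges of $\mathcal{T}$ contains at least
$k$ firm edges.
Every other cut is obtained by removing a single edge $e$ from $\mathcal{T}$,
and it contains exactly $k + \Capacity(e)$ edges of $G$.
Thus $G$ remains $k$-edge-connected if and only if, for every $e$, at most
$\Capacity(e)$ failing edges belong to demands that use $e$.

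Every demand uses an edge of capacity $1$, so at most one of its $M$ copies may
fail.
There are $3 m M$ fragile edges in total, hence
$$
\Rel_k(G) = p^{3 m M} \sum_{R \text{ feasible}} \mu^{|R|} ~ .
$$
The sum has at most $2^{3 m}$ terms, and by Lemma~\ref{lemma:Packing} its
largest term is $\mu^{m + \nu}$.
\end{proof}

\paragraph{Removing firm and parallel edges.}
Replace each firm edge $\{u, v\}$ by a new vertex $w$, joined to $u$ by $k - 1$
fragile edges and to $v$ by one fragile edge.
Call the resulting multigraph $G'$.
Since $w$ has degree $k$, all of its edges must survive.
Suppose that they do, for every new vertex.
For a cut that splits the old vertices, the cheapest side for $w$ is that of
$u$, where it contributes exactly what the firm edge did.
A cut that does not split the old vertices has at least $k$ edges.
Therefore $\Rel_k(G') = p^{k \varphi} \cdot \Rel_k(G)$, where $\varphi$ is the
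number of firm edges of $G$.
The multigraph $G'$ has at most $C_k m$ vertices and at most $C_k m$ edges,
where $C_k$ depends only on $k$.

As $W \rightarrow \infty$, the probability that the complete graph on $W$
vertices remains $k$-edge-connected tends to $1$.
Indeed, with probability tending to $1$, every two vertices keep $k$ common
neighbors.
Fix $W_0 = W_0(k, p)$ such that this probability is at least $2^{-1 / C_k}$ for
all $W \geq W_0$.
Replace each vertex $u$ of $G'$ by a complete graph on
$\max\{ W_0, \deg(u) \}$ vertices, and attach the edges at $u$ to distinct
vertices of this complete graph.
This gives a simple graph $G^*$ with $n = O(m)$ vertices.

Contraction preserves $k$-edge-connectivity, so
$\Rel_k(G^*) \leq \Rel_k(G')$.
Conversely, $G^*$ remains $k$-edge-connected if $G'$ and all the complete
graphs do, and these events are independent.
Hence $\Rel_k(G^*) \geq 2^{-m} \cdot \Rel_k(G')$.

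Let $T = 2^{-m} p^{k \varphi + 3 m M} \mu^{m + a}$.
By Lemma~\ref{lemma:UndirectedBounds},
\begin{align*}
\nu \geq a
& \quad \Longrightarrow \quad \Rel_k(G^*) \geq T ~ , \\
\nu \leq a - \delta_0 m
& \quad \Longrightarrow \quad
\Rel_k(G^*) \leq 16^m \mu^{-\delta_0 m} T \leq 4^{-m} T ~ .
\end{align*}
An approximation within a factor $2^{m / 2}$ distinguishes these cases.
Since $n = O(m)$, Theorem~\ref{gtheorem:Undirected} follows.

\section{Conclusions}
\label{section:Conclusions}
We have shown that strongly connected reliability is inapproximable at every
fixed rational survival probability, even on Eulerian digraphs, where the
complementary probability admits an FPRAS.
As a result, the expected minimum cut is a statistical feature that can be
approximated in undirected graphs with $0/1$ weights and not in directed ones,
unless $\mathrm{NP} = \mathrm{RP}$.

Several questions are not settled by our methods.
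The switches depend on one-way arcs, so Theorem~\ref{gtheorem:Directed} says
nothing about digraphs in which every arc has an antiparallel twin.
We do not give an algorithmic counterpart to
Theorem~\ref{gtheorem:Undirected}.
It would be interesting to know whether $\Rel_k$ admits an FPRAS when $k q$ is
below a small constant, and whether $2$-edge-connected spanning subgraphs can
be counted approximately.
Finally, our results do not bear on the expected length of a shortest
$(s, t)$-path, also raised in \cite{EKS09}.
That problem contains two-terminal unreliability, whose approximation
complexity is left open in \cite{FFG26}.

\end{document}
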